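\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\title{\Large\textbf{Fractional Self-repelling Motions and Their Burglars}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all scaling limits, in equilibrium, of walks on $\Z$ driven by the difference between the local times of the two adjacent edges. Up to a constant factor, they form a family $X^H$, $0\le H\le\frac12$, of self-similar processes with stationary increments and index $(2-2H)/(3-2H)$. Its two ends are the stationary true self-repelling motion and Brownian motion. The processes in between are new: their local times form a coalescing flow with the covariance of fractional Brownian motion. We also obtain new limits for walks started from zero local times, and for both families we find the law of the position given the local time profile.
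\end{abstract}

{\bf Classification}. 60F17, 60G18, 60J55, 60K35.

\section{Introduction}

Let $X=(X_t,\,t\ge0)$ be a continuous real process with $X_0=0$. We call $X$ a \emph{motion} if its occupation measure up to time $t$ has a density $L_t$, jointly continuous in time and space, and if the times
$$\tau_a^r:=\inf\{t:\,L_t(r)>a\},\qquad a>0,\ r\in\R,$$
are finite. We write $L^{a,r}:=L_{\tau_a^r}$.

The \emph{burglar problem} is to find the law of $X_1$ given $L_1$. Conditioning on local times goes back to Aldous~\cite{Al} and Warren and Yor~\cite{WY} in the Brownian case. For the true self-repelling motion (TSRM) of T\'oth and Werner~\cite{TW}, Dumaz~\cite{Du} found a uniform law on a certain interval. For the polynomially self-repelling motion (PSRM) of~\cite{Yu1,KMMP}, Yu~\cite{Yu2} found a density proportional to $\sqrt{L_1}$.

Behind these two answers lies a more basic question: which self-repelling motions are there? The TSRM is the scaling limit of a walk which sees its local times only through their gradient~\cite{T95,KP}. Erschler, T\'oth and Werner~\cite{ETW} asked whether this limit is stable under changes of such a rule, and whether other limits exist. We answer this question, in equilibrium, for the rules that read the two edges next to the walker. There is a continuum of limits, and we solve the burglar problem for all of them.

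\bigskip

Let $S$ be a nearest-neighbour walk on $\Z$ with $S_0=0$. Let $\ell_n(x+\frac12)$ be an initial value $\ell_0(x+\frac12)$ plus the number of crossings of $\{x,x+1\}$ in the first $n$ steps, and put $\nabla\ell_n(x):=\ell_n(x+\frac12)-\ell_n(x-\frac12)$. Given the past, the walk jumps from $x=S_n$ to $x+1$ with probability $p_x(\nabla\ell_n(x))$.

The \emph{equilibrium regime} is defined as follows. Let $(c_x)_{x\in\Z}$ be i.i.d.\ random probability measures on $\Z$ with full support. They may be deterministic. Set
\begin{equation}\label{rule}
p_x(2m-1):=\frac{c_x(m)}{c_x(m)+c_x(m-1)},\qquad m\in\Z.
\end{equation}
Given $(c_x)$, choose independent integers $m_x$ with laws $c_x$. Put $\nabla\ell_0(x)=2m_x$ for $x\ne0$, and $\nabla\ell_0(0)=2m_0\pm1$ with a fair sign. All probabilities are averaged over $(c_x)$. Any rule with values in $(0,1)$ determines $c_x$ up to a factor through~\eqref{rule}. So the only real assumption is that $c_x$ is summable, which says that the gradient at a site is positive recurrent. We assume neither monotonicity nor symmetry.

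We describe the limits by the joint law of their local time profiles.

\begin{definition}\label{def}
Let $b$ be continuous on $(0,\infty)$. Let $\Sigma$ be a symmetric kernel on $(0,\infty)^2$, continuous off the diagonal, with $\sigma^2(z):=\Sigma(z,z)$ of class $C^1$ and $(\Sigma(z_i,z_j))$ positive definite for distinct $z_i$.

A system of \emph{$(b,\Sigma)$-lines} started from finitely many points $(a_i,r_i)$ consists of continuous processes $(Z_i(x),\,x\ge r_i)$ with $Z_i(r_i)=a_i$. Each is absorbed at $0$ after a finite time, and two of them stay together once they meet. While they are positive, the $Z_i-\int b(Z_i)\dd x$ are local martingales, in the common filtration, with brackets $\int\Sigma(Z_i,Z_j)\dd x$.

A \emph{$(b,\Sigma)$-motion} is a motion such that, for all finite families with $r_i,r_j'\ge0$, the processes $(L^{a_i,r_i}(x),\,x\ge r_i)_i$ and $(L^{a_j',-r_j'}(-x),\,x\ge r_j')_j$ are two independent systems of $(b,\Sigma)$-lines.
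\end{definition}

The law of a system of lines is unique: apply the Stroock--Varadhan theorem~\cite{SV} up to the first collision or absorption, and induct on the number of lines. Coalescing systems of this kind were introduced by Harris~\cite{Ha}.

A Bernstein function has the form $\phi(z)=\alpha+\alpha'z+\int(1-e^{-\lambda z})\mu(\dd\lambda)$ for $z>0$, with $\alpha,\alpha',\mu\ge0$. It is concave and nondecreasing. For $\phi\not\equiv0$, put $\phi(0):=0$ and
$$\Sigma_\phi(z,z'):=\tfrac12\bigl(\phi(z)+\phi(z')-\phi(|z-z'|)\bigr).$$
This kernel is positive definite at distinct points, being a mixture of the increment covariances of an i.i.d.\ Gaussian family, Brownian motion and Ornstein--Uhlenbeck processes. We denote the $(0,\Sigma_\phi)$-motion by $X^\phi$, and by $X^H$ when $\phi(z)=z^{2H}$. For $H>0$, the kernel is then the covariance of fractional Brownian motion with Hurst index $H$.

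\begin{theorem}\label{thm:family}
For each $H\in[0,\frac12]$, the motion $X^H$ exists and is unique in law. It has stationary increments and is self-similar with index
$$\nu=\frac{2-2H}{3-2H}.$$
Almost surely, its $q$-variation on $[0,1]$ is finite for $q>1/\nu$ and infinite for $q<1/\nu$.
\end{theorem}

By the joint Ray--Knight theorem for Brownian motion~\cite{AHS}, $X^{1/2}$ is twice a standard Brownian motion. For $H=0$, the lines are coalescing Brownian motions measured from one of them, so $X^0$ is a multiple of the stationary TSRM of~\cite{TW}. The last assertion of the theorem shows that no two of the $X^H$ are time changes of each other.

Let $Y_j$ be half of the gradient at the origin during the $(j+1)$-st visit there. The limit of the walk depends on the rule only through the function
$$V(k):=\begin{cases}2\,\E\Var(c_0)&\text{if this is finite},\\ \E(Y_{2k}-Y_0)^2&\text{otherwise}.\end{cases}$$
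We shall see that $V$ extends to a Bernstein function. Define $N_n$ and $M_n$ by
$$M_n=N_n^2/V(N_n),\qquad 2N_nM_n=n.$$
Processes converge in law for the locally uniform topology, and tightness includes continuity of the limit points. Our main result is the following classification.

\begin{theorem}\label{thm:main}
Consider any walk in the equilibrium regime.
\begin{enumerate}
\item[(i)] We have $\E S_n^2\asymp M_n^2$ and $C^{-1}n^{1/2}\le M_n\le Cn^{2/3}$. The processes $(S_{\lfloor nt\rfloor}/M_n)_{t\ge0}$ are tight. They converge to $X^\phi$ along any subsequence on which $V(N_n\,\cdot)/V(N_n)\to\phi$.
\item[(ii)] There exist $\kappa_n>0$ such that $(S_{\lfloor nt\rfloor}/\kappa_n)_{t\ge0}$ converges to a nonzero process if and only if $V$ is regularly varying. In that case the index of $V$ is $2H$ for some $H\in[0,\frac12]$, and $(S_{\lfloor nt\rfloor}/M_n)_{t\ge0}$ converges to $X^H$.
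\end{enumerate}
\end{theorem}

Thus the TSRM attracts every rule with $\E\Var(c_0)<\infty$, and no rule is faster than $n^{2/3}$. The new limits arise in two simple ways. One is to give T\'oth's walk a random coupling constant at each site. The other is a repulsion that fades for steep gradients, namely a deterministic rule $p:\Z\to(0,1)$ with
\begin{equation}\label{lamperti}
p(-\delta)=1-p(\delta),\qquad p(\delta)=\frac12-\frac{\theta}{2\delta}+o\Bigl(\frac1\delta\Bigr)\quad(\delta\to\infty).
\end{equation}

\begin{proposition}\label{prop:ex}
(i) Let $p_x(\delta)=(1+e^{\beta_x\delta})^{-1}$ with i.i.d.\ $\beta_x>0$. If $\E[1/\beta_0]<\infty$, then $H=0$. If $\PP(\beta_0\le\eps)$ is regularly varying at $0$ with index $\gamma\in[0,1)$, then $H=(1-\gamma)/2$ and $\nu=(1+\gamma)/(2+\gamma)$.

(ii) Assume~\eqref{lamperti}. If $\theta>3$, then $H=0$. If $1<\theta<3$, then $H=(3-\theta)/4$ and $\nu=(1+\theta)/(3+\theta)$.
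\end{proposition}

Without equilibrium we have no full classification, but we can treat the rules~\eqref{lamperti}. Let $1<\theta<3$ and $H=(3-\theta)/4$. Let $\mathbf n$ be the Bessel excursion measure~\cite{PY} with the following description. We have $\mathbf n(\max e>y)=y^{-1-\theta}$. Given this event, $e$ is a Bessel process of dimension $3+\theta$ from $0$ until it hits $y$, and afterwards one of dimension $1-\theta$, absorbed at $0$. Put
\begin{equation}\label{hat}
\hat b(z):=\frac H2z^{2H-1},\qquad\hat\Sigma(z,z'):=\kappa\int_0^{z\wedge z'}\mathbf n[e_{z-u}\,e_{z'-u}]\,\dd u,
\end{equation}
where the constant $\kappa$ is chosen so that $\hat\Sigma(z,z)=z^{2H}$.

\begin{theorem}\label{thm:flat}
Assume~\eqref{lamperti} with $1<\theta<3$, and let $\ell_0\equiv0$. There is a sequence $M_n$, regularly varying with index $(1+\theta)/(3+\theta)$, such that $(S_{\lfloor nt\rfloor}/M_n)_{t\ge0}$ converges to the unique $(\hat b,\hat\Sigma)$-motion $\hat X^H$.
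\end{theorem}

Finally, let $I(L_1)$ be the connected component of $\{L_1>0\}$ that is farthest from the origin. It is almost surely well defined.

\begin{theorem}\label{thm:burglar}
For $X=\hat X^H$ and for $X=X^H$, given $L_1$, the position $X_1$ has a density carried by $I(L_1)$. On this interval the density is proportional to
\begin{align*}
&L_1(r)^H&&\text{if }X=\hat X^H,\\
&L_1(r)^H\exp\Bigl(\frac{H(1-H)}2\int_{r_0}^r\operatorname{sgn}(x)L_1(x)^{2H-2}\dd x\Bigr)&&\text{if }X=X^H,
\end{align*}
where $r_0$ is any point of $I(L_1)$.
\end{theorem}

As $H$ runs through $(0,\frac12)$, the first formula joins Dumaz's uniform law to Yu's square-root law.

\bigskip

The reduction of the walk to one Markov chain per site is due to T\'oth~\cite{T95}, and stationary regimes of the above type appear in~\cite{TW,ETW}. Convergence to the TSRM was proved by Newman and Ravishankar~\cite{NR} for a lattice-filling curve, and by Kosygina and Peterson~\cite{KP} for T\'oth's walk. Exponents between $\frac12$ and $\frac23$ occur in~\cite{T94}, for rules which also depend on the absolute height of the local time. The idea of constructing a motion as a limit of walks and characterizing it by a joint Ray--Knight theorem is that of Kosygina, Mar\^ech\'e, Mountford and Peterson~\cite{KMMP}. Their general theorem assumes pure power scaling, whereas we need arbitrary subsequential limits, so we prove a variant.

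\paragraph{Structure of the paper.}
Section~\ref{sec:chain} studies the gradient at one site. Section~\ref{sec:lines} passes from lines to motions. Section~\ref{sec:eq} contains the results on equilibrium, and Section~\ref{sec:flat} treats zero initial local times. The burglar problem is solved in Section~\ref{sec:burglar}. We use Karamata's theorems and Potter's bounds~\cite{BGT} freely, and $C$ denotes constants that may change from line to line.

\section{The gradient chain}\label{sec:chain}

An excursion of $S$ to the right of $x$ raises the gradient at $x$ by $2$, and one to the left lowers it by $2$. Given the rules, we can therefore build $S$ from independent nearest-neighbour chains $Y^x$, which step up from $u$ with probability $p_x(2u)$. The chain $Y^x$ starts from half the gradient at the first visit to $x$, and its steps are the successive departures from $x$. On $\Z+\frac12$, a step between $m-\frac12$ and $m+\frac12$ is said to have \emph{label} $m$. By~\eqref{rule}, this edge has conductance $c_x(m)$.

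For $x\ge1$, let $F_x(k)$ be the number of up-steps of $Y^x$ before its $k$-th down-step, with $F_x(0)=0$. These maps are i.i.d.\ and nondecreasing. Put
$$D_k:=F_1(k)-k,\qquad v(k):=\E D_k^2,\qquad Z^{k,x}(y):=F_{y-1}\circ\dots\circ F_x(k)\quad(y\ge x).$$
We call $Z^{k,x}$ a \emph{discrete line}, and say that it dies when it hits $0$. The first $k$ excursions of $S$ into $[x,\infty)$ contain exactly $Z^{k,x}(y)$ steps from $y-1$ to $y$. For $x\le-1$ we make the same definitions with the two directions exchanged.

In all our cases lines die almost surely (Lemmas~\ref{lem:surv} and~\ref{lem:flatlines}), and each $Y^x$ makes infinitely many steps in both directions. Hence these excursions are finite, and $S$ visits every site infinitely often.

The rest of this section concerns the equilibrium regime. The first step of $S$ goes to the right with probability $\frac12$. On this event the new gradient has the form $2m_1-1$ at the walker and $2m_x$ elsewhere, where the $m_x$ are again independent with laws $c_x$. After a step to the left, the same holds with $2m_{-1}+1$ at the walker. So the environment seen from the walker is stationary, and \emph{$S$ has stationary increments}.

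Extend $Y=Y^0$ to a stationary chain indexed by $\Z$. Given $c_0$, it is reversible, and its steps have fair signs and labels of law $c_0$. Let $\PP^\downarrow$ and $\PP^\uparrow$ be its laws conditioned on the sign of the step ending at time $0$. These are the laws of $Y^x$ for $x\ge1$ and for $x\le-1$, respectively.

\begin{lemma}\label{lem:chain}
\begin{enumerate}
\item[(i)] The sequence $(D_k)$ is centred and has stationary increments. The same holds on the left of the origin, with the same law for each $D_k$.
\item[(ii)] $\PP(|D_k|\ge j)\le C\exp\bigl(-j^2/(C(k+j))\bigr)$.
\item[(iii)] $V$ extends to a Bernstein function, and $v(k)\sim V(k)$ as $k\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Under $\PP^\downarrow$, the $k$-th down-step occurs at time $2k+D_k$. This law is invariant under the shift to the next down-step, and by Kac's formula that step takes mean time $2$. This gives the first assertion. Time reversal preserves the law of $Y$ and exchanges up-steps with down-steps, which gives the second.

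(ii) We use the forward--backward decomposition of Lyons and Zheng~\cite{LZ}. Let $d(u)$ be the drift at $u$. Then
$$2(Y_t-Y_0)=\sum_{i<t}\bigl(Y_{i+1}-Y_i-d(Y_i)\bigr)-\sum_{i<t}\bigl(Y_i-Y_{i+1}-d(Y_{i+1})\bigr)+d(Y_0)-d(Y_t).$$
The summands are bounded forward and backward martingale differences, so Azuma's inequality gives
\begin{equation}\label{LZ}
\PP\Bigl(\max_{t\le T}|Y_t-Y_0|\ge j\Bigr)\le Ce^{-j^2/(CT)}.
\end{equation}
If $D_k\ge j$, then $Y_{2k+j-1}-Y_0\ge j$. If $D_k\le-j$, then $Y_{2k-j}-Y_0\le-j$. Since $\PP^\downarrow\le2\PP$, the bound follows.

(iii) Let $\eta_k$ be the label of the $k$-th down-step, so that $D_k=\eta_k-\eta_0$. Given the rule $c$, this is an irreducible aperiodic stationary chain with marginal $c$. Hence $\E[D_k^2\mid c]$ tends to $2\Var(c)\in(0,\infty]$ and is at most $4\Var(c)$. Thus $v(k)\to2\E\Var(c_0)$, which settles the case where this is finite.

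Otherwise $v(k)\to\infty$. Fix $\eps>0$, and let $J$ be the largest $|i|$ with $|Y_{2k+i}-Y_{2k}|>\eps|i|$, or $0$ if there is none. By~\eqref{LZ}, $\E J^2\le C_\eps$ uniformly in $k$. Since $D_k=Y_{2k+D_k}-Y_0$,
$$|D_k-(Y_{2k}-Y_0)|\le\eps|D_k|+J.$$
The same estimate holds under $\PP^\uparrow$, with a change of sign. Averaging the two gives $|\sqrt{V(k)}-\sqrt{v(k)}|\le\eps\sqrt{v(k)}+C_\eps$, so $v\sim V$.

For bounded $f$, the spectral theorem gives $\E(f(Y_{2k})-f(Y_0))^2=\int_{[0,1]}(1-s^k)\mu_f(\dd s)$ with $\mu_f\ge0$. This is a Bernstein function of $k$. Let $f$ run through truncations of the identity. Bernstein functions bounded at $1$ are precompact, and their pointwise limits are Bernstein~\cite[Chapter~3]{SSV}. This proves (iii).
\end{proof}

Put $M(K):=K^2/V(K)$.

\begin{lemma}\label{lem:surv}
Let $1\le k\le K$. With $\gamma=\frac12$, a line started from height $k$ satisfies
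\begin{equation}\label{surv}
\begin{aligned}
\PP(\text{it reaches }K)&\le C(k/K)^\gamma,\\
\PP(\text{it is alive after $j$ steps})&\le C(k/K)^\gamma\bigl(1+M(K)/j\bigr).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
For $d\ge-z$ we have $\sqrt{z+d}\le\sqrt z+d/(2\sqrt z)-C^{-1}z^{-3/2}(d^2\wedge z^2)$. Lemma~\ref{lem:chain} and $\PP(D_z\ne0)>0$ give $\E[D_z^2\wedge z^2]\ge V(z)/C$ for all $z\ge1$. By concavity, $z^{-3/2}V(z)$ decreases. So the square root of the line is a supermartingale, with drift at most $-\sqrt K/(CM(K))$ while the line is in $(0,K)$. By optional stopping, the line reaches $K$ with probability at most $(k/K)^{1/2}$, and its mean exit time from $(0,K)$ is at most $C(k/K)^{1/2}M(K)$. Markov's inequality concludes.
\end{proof}

\section{From lines to motions}\label{sec:lines}

We repeatedly use the fact that $L_t$ increases with $t$:
\begin{equation}\label{order}
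L_t(r)<a\ \Rightarrow\ L_t\le L^{a,r},\qquad L_t(r)>a\ \Rightarrow\ L_t\ge L^{a,r}.
\end{equation}

\begin{lemma}\label{lem:unique}
There is at most one $(b,\Sigma)$-motion in law.
\end{lemma}

\begin{proof}
Let $a>0$ and $r\ge0$. The part of $L^{a,r}$ to the right of $r$ is a line. For $0\le y<r$, the variable $L^{a',y}(r)$ has no atom in $(0,\infty)$, so~\eqref{order} gives
\begin{equation}\label{dual}
L^{a,r}(y)=\sup\{a'\in\mathbb Q_{>0}:\,L^{a',y}(r)<a\}\qquad\text{a.s.}
\end{equation}
This is almost surely positive, since a line started near $0$ is likely to stay small.

Thus $A:=L^{a,r}(0)$ is independent of the lines on the left. For $y<0$, the map $a'\mapsto L^{a',0}(y)$ is monotone and continuous in law, hence continuous in probability. By independence it has almost surely no jump at $A$. So~\eqref{order} gives
\begin{equation}\label{subst}
L^{a,r}(y)=\sup\{L^{a',0}(y):\,a'\in\mathbb Q,\ 0<a'<A\}\qquad\text{a.s.}
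\end{equation}

The case $r<0$ is symmetric. Hence the lines started from rational points determine $L^{a,r}$ and $\tau_a^r=\int L^{a,r}$ for all rational $(a,r)$. These times are dense, because in every time interval the local time increases at some rational level. As $X_{\tau_a^r}=r$, the path is a fixed measurable function of these lines.
\end{proof}

Now let $N\to\infty$ along some sequence, with $M:=N^2/V(N)\to\infty$. For $x\ne0$, let $E_n(x)$ count the steps, among the first $n$, that enter $x$ from the side of the origin. Put
$$X^N_t:=S_{\lfloor2NMt\rfloor}/M,\qquad L^N_t(x/M):=E_{\lfloor2NMt\rfloor}(x)/N,$$
and interpolate $L^N_t$ linearly in space. We suppose that $Y^0_j/j\to0$ almost surely, and that the following hold on both sides of the origin. Here $(b,\Sigma)$ is as in Definition~\ref{def}, with $|b(z)|\le C$ and $\sigma^2(z)\le Cz$ for $z\ge1$.

\begin{enumerate}
\item[(A)] If $k/N\to z>0$ and $l/N\to z'>0$ with $z\ne z'$, then
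$$\frac{N\,\E D_k}{V(N)}\to b(z),\qquad\frac{\E D_k^2}{V(N)}\to\sigma^2(z),\qquad\frac{\E D_kD_l}{V(N)}\to\Sigma(z,z'),$$
and $\E[D_k^2;\,|D_k|>N^{2/3}]=o(V(N))$.
\item[(B)] For each $K$, the maximum divided by $N$ and the lifetime divided by $M$ of a line started from $\lfloor KN\rfloor$ are tight.
\item[(C)] For all $K,\eta>0$ there is $\delta>0$ with the following property for large $N$. Two lines started at the same site from $k$ and $k+g$, where $0\le k\le KN$ and $0\le g\le\delta N$, ever differ by $\eta N$ with probability at most $\eta$.
\end{enumerate}

\begin{proposition}\label{prop:conv}
Under these assumptions, $L^N$ is tight, and so is the range of $X^N$ up to any fixed time. If $X^N$ is tight, then it converges to the $(b,\Sigma)$-motion.
\end{proposition}

\begin{proof}
For $r\ge0$, let $Z^N_{a,r}$ be the rescaled line started from height $\lfloor aN\rfloor$ at site $\lfloor rM\rfloor+1$. Let $T^N_{a,r}$ be the rescaled time at which the corresponding $\lfloor aN\rfloor$ excursions are completed. At that time, $L^N$ coincides with $Z^N_{a,r}$ to the right of the starting site. We use the same objects on the left.

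\medskip\noindent\emph{Step 1: lines.} By (A) and the diffusion approximation of Markov chains~\cite[Chapter~11]{SV}, finitely many rescaled lines converge to a solution of the martingale problem, as long as they stay apart and in a compact subset of $(0,\infty)$. By (B), they do not escape to infinity and they die. By (C) and the Markov property, two lines that come close stay close, and a line that comes close to $0$ stays close to $0$. Hence each line is tight, and every joint limit point is a system of $(b,\Sigma)$-lines $Z_{a,r}$. The two sides are independent.

\medskip\noindent\emph{Step 2: local times.} We have $E_n(1)-E_n(-1)=Y^0_j-Y^0_0$ with $j=E_n(1)+E_n(-1)$. So the two halves of $L^N_t$ agree at the origin up to $o(1)$, as long as they are bounded there. With (B), this shows that the time $T^N_{a,0}$ and the height and support of the profile at that time are tight.

The bounds on $b$ and $\sigma$ imply that $\min_{[0,r]}Z_{a,0}\to\infty$ in probability as $a\to\infty$. Hence every $T^N_{a,r}$ is tight, and for each $T$ we have $T^N_{a,0}>T$ with high probability when $a$ is large. So we can choose $K$ such that, with high probability, $L^N_T\le K$ and $|X^N|\le K$ on $[0,T]$.

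Fix $\eps>0$, and start lines from the points $(i\eps,j\delta)$ with $1\le i\le K/\eps+2$ and $|j|\le K/\delta$. By Step~1 and the exponential martingale inequality, the probability that one of them moves by $\eps/2$ within distance $2\delta$ has limit superior at most $C\delta^{-1}e^{-1/(C\delta)}$, where $C=C(\eps,K)$. Outside this event, the discrete form of~\eqref{order} traps each $L^N_t$, $t\le T$, between two lines of the grid, or between one of them and $0$. Its oscillation on any interval of length $\delta$ is then at most $C'\eps$, with $C'$ absolute.

Thus the $L^N_t$ are equicontinuous in space, uniformly in $t\le T$. For $s<t$ we also have $L^N_t\ge L^N_s$ and $\int(L^N_t-L^N_s)\le2(t-s)+o(1)$. Together these give equicontinuity in time, so $L^N$ is tight.

\medskip\noindent\emph{Step 3: identification.} Suppose that $X^N$ is tight. Pass to a subsequence along which $X^N$, $L^N$ and countably many $(T^N_{a,r},Z^N_{a,r})$ converge jointly. The edge on the inner side of $x$ has been crossed $2E_n(x)$ or $2E_n(x)-1$ times, so $L$ is the occupation density of $X$.

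Moreover, $L_{T_{a,r}}=Z_{a,r}$ on $[r,\infty)$. For $a'>a$ it follows that $T_{a,r}\le\tau_a^r\le T_{a',r}<\infty$, and hence that $Z_{a,r}\le L^{a,r}\le Z_{a',r}$ on $[r,\infty)$. Letting $a'\downarrow a$ and using (C), we get $L^{a,r}=Z_{a,r}$ there. The same holds on the left. So $X$ is a $(b,\Sigma)$-motion, and Lemma~\ref{lem:unique} concludes.
\end{proof}

\section{Scaling limits in equilibrium}\label{sec:eq}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $M_n^2/n=N_n/(2V(N_n))$, which is nondecreasing, and $M_n^3/n^2=1/(4V(N_n))$, which is nonincreasing. This gives the bounds on $M_n$. The proof rests on two claims.

\medskip\noindent\textbf{Claim 1.} For every $q\ge1$, $\E\max_{j\le n}|S_j|^q\le C_qM_n^q$.

\medskip
We may assume $N_n\ge1$. Let $k=\lceil N_n\rceil$. Apply~\eqref{surv} with $K$ a large multiple of $k$. We obtain a constant $C_0>4$ such that a line started from $k$ dies within $B:=\lceil C_0M_n\rceil$ steps with probability at least $\frac34$.

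Cut the positive integers into blocks of $2B$ sites. Call a block \emph{slow} if $Z^{k,y}(y+B)=0$ for at least half of the sites $y$ in its first half. Blocks are slow independently, each with probability at least $\frac12$ by Markov's inequality. Before passing a slow block, the walk must complete $k$ excursions into $[y,\infty)$ for each such $y$. This takes at least $kB/2>n$ steps. Hence $\PP(\max_{j\le n}S_j>2Bi)\le2^{-i}$. The same holds on the left, and Claim~1 follows.

\medskip\noindent\textbf{Claim 2.} The processes $S_{\lfloor nt\rfloor}/M_n$ are tight, and they converge to $X^\phi$ along any subsequence on which $V(N_n\,\cdot)/V(N_n)\to\phi$.

\medskip
By stationarity of the increments and Claim~1, $\E|S_{i+j}-S_i|^4\le CM_j^4\le CM_n^4(j/n)^2$ for $j\le n$. Kolmogorov's criterion gives tightness.

We check the assumptions of Proposition~\ref{prop:conv}. The limit $\phi$ is a Bernstein function with $\phi(1)=1$, and the convergence is locally uniform on $(0,\infty)$. By Lemma~\ref{lem:chain}(i),
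$$\E D_k=0,\qquad\E D_kD_l=\tfrac12\bigl(v(k)+v(l)-v(|k-l|)\bigr).$$
With parts (ii) and (iii) of that lemma, this gives (A) for $(0,\Sigma_\phi)$. Lemma~\ref{lem:surv} gives (B). The gap between two lines is a nonnegative martingale, so Doob's inequality gives (C). Finally, $Y_j/j\to0$ by~\eqref{LZ}. This proves Claim~2.

\medskip
The functions $V(N\,\cdot)/V(N)$ are precompact, so every limit point of the walk is some $X^\phi$. Such a limit has stationary increments and unbounded range. If $X^\phi_1$ vanished almost surely, the path would be periodic, which is impossible. Hence $\liminf\E S_n^2/M_n^2>0$, and (i) is proved.

If $V$ is regularly varying, then its index lies in $[0,1]$ by concavity, and (i) gives convergence to $X^H$.

Conversely, suppose that $S_{\lfloor nt\rfloor}/\kappa_n$ converges to a nonzero process $X$. By (i), $M_n/\kappa_n$ is bounded away from $0$ and $\infty$. Take a subsequence on which $M_n/\kappa_n\to\lambda$ and $V(N_n\,\cdot)/V(N_n)\to\phi$. Then $X$ has the law of $\lambda X^\phi$, which is the motion $X^\psi$ with $\psi(z)=\lambda^{-3}\phi(\lambda z)$. Put $N_n':=n/(2\kappa_n)$. Along the subsequence $N'_n\sim\lambda N_n$, so
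$$\frac{\kappa_n}{(N_n')^2}\,V(zN_n')\to\psi(z),\qquad z>0.$$
The law of $X$ determines $\psi$ through the brackets of its lines. Hence this convergence holds along the full sequence.

By convergence of types, $\kappa_{n+1}/\kappa_n\to1$, and so $N'_{n+1}/N'_n\to1$. Since $V$ is concave and nondecreasing, we conclude that $V(zN)/V(N)\to\psi(z)/\psi(1)$ as $N\to\infty$ through the reals. Thus $V$ is regularly varying.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
(i) Here $c_x(m)\propto e^{-\beta_xm^2}$. Its variance is asymptotic to $1/(2\beta_x)$ as $\beta_x\to0$, and is bounded away from that limit. This settles the first case.

Let $V_\beta(k):=\E[(Y_{2k}-Y_0)^2\mid\beta_0=\beta]$. As $\beta\to0$, the process $\sqrt\beta\,Y_{\lfloor t/\beta\rfloor}$ converges, with its second moments, to the stationary solution of $\dd U=-U\dd t+\dd B$. Hence
$$V_\beta(k)\sim(1-e^{-2\beta k})/\beta$$
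when $\beta k$ stays in a compact subset of $(0,\infty)$. Also $V_\beta(1)\to2$, and $V_\beta(k)\le2\Var(Y_0\mid\beta)\sim1/\beta$. As $V_\beta$ is concave and nondecreasing, the equivalence is uniform in $k\ge1$.

In the second case $\E[1/\beta_0]=\infty$, and values of $\beta_0$ bounded below contribute $O(1)$ to $V$. Therefore
$$V(k)\sim\E\frac{1-e^{-2\beta_0k}}{\beta_0}=\int_0^{2k}\E e^{-\beta_0u}\,\dd u,$$
which is regularly varying with index $1-\gamma$.

(ii) Since $c(m)/c(m-1)=1-\theta/m+o(1/m)$, the measure $c$ is symmetric and regularly varying with index $-\theta$. Its variance is finite if $\theta>3$.

Let $1<\theta<3$. The drift of $Y$ at $u$ is $-(\theta+o(1))/(2u)$. The probability that $Y$, started from $\frac12$, reaches $\sqrt n$ before $-\frac12$ is
\begin{equation}\label{rho}
\rho(n)\sim\frac{(1+\theta)\,c(\lfloor\sqrt n\rfloor)}{c(0)\sqrt n},
\end{equation}
which is regularly varying with index $-(1+\theta)/2$. Started near $y\sqrt t$, the chain $Y_{\lfloor t\,\cdot\rfloor}/\sqrt t$ converges to a Bessel process $R$ of dimension $1-\theta$, started from $y$ and absorbed at $0$. Away from $0$ this is the usual diffusion approximation. Absorption follows from the form of the scale function and from $t\rho(t)\to0$.

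We also have $\E[(Y_t-u)^4\mid Y_0=u]\le Ct^2$ for all $u$. Indeed, above level $\sqrt t$ the drift is $O(t^{-1/2})$. Once the chain has reached that level, we use that $Y^{2i}$ has drift $O(1+Y^{2i-2})$ for $i=1,2$.

By reversibility,
$$\E(Y_t-Y_0)^2=\E\bigl[(Y_t-Y_0)^2\bigl(\ind_{\{|Y_t|<|Y_0|\}}+\ind_{\{|Y_t|\le|Y_0|\}}\bigr)\bigr].$$
Given $Y_0=u$, the expectation on the right is at most $C(u^2\wedge t)$. Dominated convergence now gives
$$\frac{\E(Y_t-Y_0)^2}{t^{3/2}c(\lfloor\sqrt t\rfloor)}\to4\int_0^\infty y^{-\theta}\,\E_y[(R_1-y)^2;\,R_1<y]\,\dd y\in(0,\infty).$$
So $V$ has index $(3-\theta)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Proposition~\ref{prop:ex}(i) realizes every $H\in[0,\frac12]$. So $X^H$ exists and has stationary increments, and it is unique by Lemma~\ref{lem:unique}. The process $\lambda^{-\nu}X^H_{\lambda t}$ is a motion whose kernel is multiplied by $\lambda^{3\nu-2+2H(1-\nu)}=1$. Self-similarity follows from uniqueness.

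By Claim~1, $X^H_1$ has all moments. Hence the paths are H\"older of every order below $\nu$, and have finite $q$-variation for $q>1/\nu$.

Let $O>0$ be the oscillation of $X^H$ on $[0,1]$, and cut $[0,1]$ into $n$ equal intervals. By Markov's inequality, with probability at least $1-2\PP(O<\eps)$, the oscillation is at least $\eps n^{-\nu}$ on half of them. The $q$-variation is then at least $\frac12\eps^qn^{1-q\nu}$. For $q<1/\nu$, let $n\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Zero initial local times}\label{sec:flat}

We now assume~\eqref{lamperti} with $1<\theta<3$, and $\ell_0\equiv0$. The two sides of the origin are mirror images in law, and $Y^0$ is positive recurrent. For $x\ge1$, the chain $Y^x$ starts from $-\frac12$, and $D_k$ is the label of the $k$-th down-step of $Y^1$. This starting point has positive probability in equilibrium, so~\eqref{LZ} and Lemma~\ref{lem:chain}(ii) remain valid. In this section we take $V(N):=v(\lfloor N\rfloor)$.

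The lines now have a drift, and $\E D_k$ is a small difference of two larger terms. We compute it by a cancellation along each excursion. Start $Y$ from $\frac12$, and kill it at the time $\zeta$ of its first step to $-\frac12$. Let $U_n$ and $W_n$ be the labels of its $n$-th up-step and $n$-th down-step, set to $0$ if there is no such step. Put
$$g(n):=\E W_n^2,\qquad G(n):=\sum_{j\le n}\E(W_j-U_j).$$

\begin{lemma}\label{lem:exc}
If $n/N\to u>0$ and $n'/N\to u'>0$, then both $\E U_nU_{n'}$ and $\E W_nW_{n'}$ are asymptotic to $N\rho(N)\,\mathbf n[e_{2u}e_{2u'}]$. In particular, $g$ is regularly varying with index $2H-1\in(-1,0)$. Moreover, $G(n)\sim g(n)/2$ and $\E W_n=o(g(n))$.
\end{lemma}

\begin{proof}
We need three facts about the killed chain.

First, on the set where the maximum exceeds $\eps$, the law of $Y_{\lfloor N\cdot\rfloor}/\sqrt N$ divided by $\rho(N)$ converges to $\mathbf n$. Indeed, the total masses converge by~\eqref{rho}. Conditioned to reach $\eps\sqrt N$, the chain is until then the Doob transform by its scale function, with drift $(2+\theta+o(1))/(2u)$ at $u$. By Lamperti's theorem~\cite{La}, a nonnegative nearest-neighbour chain with this drift converges under diffusive scaling to the Bessel process of dimension $3+\theta$. The rest of the path was treated after~\eqref{rho}.

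Second, $\PP(\zeta>n)\le C\rho(n)$. The formula for mean hitting times of birth--death chains gives $\E[\zeta\mid Y_0=u]\le Cu^2$. Decompose the stationary chain $\bar Y$ at its last step with label $0$. This gives
$$\frac{c(0)}2\sum_{j\ge n}\PP(\zeta>j)=\PP(\bar Y_0,\dots,\bar Y_n>0)\le C\,\E\bigl[1\wedge(\bar Y_0^2/n)\bigr]\le Cn\rho(n),$$
and the bound follows by monotonicity.

Third, for fixed $T$ and $y\ge2$, we have $\PP(\max_{t\le TN}Y_t>y\sqrt N)\le C\rho(N)e^{-y^2/C}$. This follows from Azuma's inequality after the hitting time of $\sqrt N$, above which the drift is negative.

Now the $n$-th up-step and down-step occur at times $2n-U_n$ and $2n+W_n-1$. If $W_n=m\ge1$, then $n+m-1$ up-steps precede the $n$-th down-step. Their labels, with multiplicity, are $W_1,\dots,W_n$ together with $1,\dots,m-1$. Hence
\begin{equation}\label{cancel}
\sum_{j\le n}(W_j-U_j)=\sum_{j=n+1}^{n+m-1}U_j-\frac{m(m-1)}2.
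\end{equation}
If $W_n=0$, the left side vanishes. So under the convergence in the first fact, $U_n/\sqrt N$ and $W_n/\sqrt N$ tend to $e_{2u}$, and~\eqref{cancel} divided by $N$ tends to $e_{2u}^2-\frac12e_{2u}^2$.

All these quantities vanish unless $\zeta>n$. By the second fact, excursions of height at most $\eps\sqrt N$ thus contribute $O(\eps^2N\rho(N))$ to the expectations. The third fact gives uniform integrability on $\{W_n\le n\}$, and similarly for $n'$. The complement is negligible, because $U_j\le j$ and~\eqref{LZ} gives $\PP(W_n\ge j)\le Ce^{-j/C}$ for $j\ge n$. This proves the asymptotics.

Finally, $\E W_n\le(\PP(\zeta>n)g(n))^{1/2}\le Cg(n)/\sqrt n$.
\end{proof}

\begin{lemma}\label{lem:flatA}
The function $v$ is regularly varying with index $2H$, and (A) holds for the pair~\eqref{hat}. Moreover, $\E[(D_{k+j}-D_k)^2\wedge j^2]\ge v(j)/C$ for all $k\ge0$ and $j\ge1$.
\end{lemma}

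\begin{proof}
Start $Y$ from $-\frac12$. Let $A_i$ be the probability that the $i$-th down-step has label $0$, with $A_0=1$ and $A_{-1}=0$. Let $B_i$ be the probability that an up-step with label $0$ occurs after exactly $i$ down-steps. Such steps can only occur at times $2i$ and $2i+1$, respectively. Both sequences converge to $c(0)$.

For bounded $f$, the spectral theorem gives $\E f(Y_{2i})=\int_{[0,1]}s^i\mu(\dd s)$ for a finite signed measure $\mu$. So the successive differences of this sequence are absolutely summable and $o(1/i)$. Now $A_{i+1}$ is of this form, and
$$B_i-A_{i+1}=\PP(Y_{2i+2}>0)-\PP(Y_{2i}>0).$$
Hence both $A_i-A_{i-1}$ and $B_i-A_i$ are absolutely summable and $o(1/i)$.

Decompose at the last step with label $0$, and use the symmetry of the rule. For $f(0)=0$ we get
\begin{equation}\label{renewal}
\E f(D_k)=\sum_{i=0}^{k-1}\bigl(B_i\,\E f(W_{k-i})+A_i\,\E f(-U_{k-i})\bigr).
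\end{equation}
By Lemma~\ref{lem:exc}, $v(k)\sim2c(0)\sum_{n\le k}g(n)\sim c(0)kg(k)/H$. Taking $f(x)=x$ and summing by parts,
$$\E D_k=\sum_{i=0}^{k-1}(B_i-A_i)\,\E W_{k-i}+\sum_{i=0}^{k-1}(A_i-A_{i-1})\,G(k-i).$$
The terms with $i>k/2$ contribute $o(1/k)\sum_{n\le k}g(n)=o(g(k))$. Dominated convergence applies to the others. Therefore
\begin{equation}\label{drift}
\E D_k\sim\frac{c(0)}2\,g(k)\sim\frac H2\,\frac{v(k)}k.
\end{equation}

Let $k<l$. Consider first the event that a step with label $0$ occurs after the $k$-th down-step and no later than the $l$-th. Given the past up to the first such step, $D_l$ has bounded mean, because $\E D_j$ and $\E W_j$ are bounded. So this event contributes $O(\E|D_k|)=O(\sqrt{v(k)})$ to $\E D_kD_l$. As in~\eqref{renewal}, its complement contributes
$$\sum_{i=0}^{k-1}\bigl(B_i\,\E W_{k-i}W_{l-i}+A_i\,\E U_{k-i}U_{l-i}\bigr).$$
When $k$ and $l$ are of order $N$, the Cauchy--Schwarz inequality bounds the terms with $k-i\le\eps N$ by $O(\eps^Hv(N))$. Lemma~\ref{lem:exc} applies to the rest, and shows that $\E D_kD_l/v(N)\to\hat\Sigma(z,z')$. The truncation condition in (A) follows from Lemma~\ref{lem:chain}(ii).

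The kernel $\hat\Sigma$ is continuous and homogeneous of degree $2H$. With $e_t=0$ for $t\le0$,
$$\sum_{i,j}\lambda_i\lambda_j\hat\Sigma(z_i,z_j)=\kappa\int_0^\infty\mathbf n\Bigl[\Bigl(\sum_i\lambda_ie_{z_i-u}\Bigr)^2\Bigr]\dd u.$$
For distinct $z_i$ and $\lambda\ne0$ this is positive, as one sees by taking $u$ just below the largest $z_i$ with $\lambda_i\ne0$.

For the last assertion, restrict to $\{D_k=0\}$. This event has probability $A_k\ge1/C$, and on it $D_{k+j}$ has the law of $D_j$. By the tail bound, $\E[D_j^2\wedge j^2]\ge v(j)/C$.
\end{proof}

\begin{lemma}\label{lem:flatlines}
(i) The bounds~\eqref{surv} hold with $\gamma=(1-H)/2$.

(ii) Fix $0<\eps<K$ and $\eta,\delta>0$. Start two lines at the same site from $k\in[\eps N,KN]$ and $k+j$, and stop them when the lower one leaves $[\eps N,KN]$. For large $N$, each of the following events has probability at most $Cj/N$: their gap reaches $\eta N$; they make $\lfloor\delta M\rfloor$ steps without merging or being stopped.
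\end{lemma}

\begin{proof}
(i) By~\eqref{drift} and the tail bound,
$$\E(k+D_k)^\gamma-k^\gamma=\frac\gamma2\bigl(H+\gamma-1+o(1)\bigr)k^{\gamma-2}v(k),$$
which is negative for large $k$. From each of the finitely many remaining heights, the line dies in one step with positive probability. So for $C_0$ large, the function $k^\gamma+C_0\ind_{\{k>0\}}$ has drift at most $-k^{\gamma-2}v(k)/C$ at every $k\ge1$. We conclude as in Lemma~\ref{lem:surv}.

(ii) We may decrease $\eta$, and we may assume $j<\eta N$. Put $R=4\eta N$, $\alpha=\frac12-H$, and
$$\psi(j):=\int_0^j\bigl(1-(u/R)^\alpha\bigr)_+\dd u.$$
Suppose that the current heights are $k$ and $k+j$, with $1\le j<\eta N$. The next increment of the gap is $\Delta=D_{k+j}-D_k\ge-j$, and by concavity
$$\psi(j+\Delta)\le\psi(j)+\psi'(j)\Delta-C^{-1}R^{-\alpha}j^{\alpha-1}(\Delta^2\wedge j^2).$$
We have $\alpha-1+2H<0$. So Lemma~\ref{lem:flatA} and Potter's bound show that the term subtracted has mean at least
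$$C^{-1}v(R)/R\sim C^{-1}(4\eta)^{2H-1}v(N)/N,$$
with $C$ independent of $\eta$. On the other hand, $|\E\Delta|\le C_\eps v(N)/N$ by~\eqref{drift}.

As $2H<1$, we can choose $\eta$ so small that the drift of $\psi(\text{gap})$ is at most $-v(N)/N=-N/M$. This holds until the lines merge, are stopped, or differ by $\eta N$. Since $\psi(j)\le j$ and $\psi(\eta N)\ge N/C$, optional stopping gives both bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Condition (A) is Lemma~\ref{lem:flatA}, and (B) follows from Lemma~\ref{lem:flatlines}(i). For (C), take $\eps$ small and the upper bound of the interval in Lemma~\ref{lem:flatlines}(ii) large. With high probability the gap then stays below $(\eps\wedge\eta)N$ until the lower line falls below $\eps N$. After that time both lines stay below $\eta N$ with high probability, by part~(i).

By Proposition~\ref{prop:conv}, it remains to prove that $X^N$ is tight. Its range is tight, so it suffices to show the following for $0<r<r'$ and $T>0$: the shortest crossing of $[r,r']$ before time $T$, in either direction, has a duration bounded away from $0$ in probability. Let $x=\lfloor(r+r')M/2\rfloor$. Since $L^N$ is tight, it is enough to show that every such crossing raises $E_\cdot(x)$ by at least $\eta N$, with probability tending to $1$ as $N\to\infty$ and then $\eta\to0$. We omit integer parts.

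Choose successively $K$, $\eps<K$ and $\delta<(r'-r)/2$ so that the following hold with high probability, where $x_\pm:=x\pm\delta M$.
\begin{itemize}
\item $L^N_T\le K$.
\item The line started at $x$ from height $4\eps N$ dies before $r'M$.
\item The four lines started at $x_-$ and $x$ from heights $2\eps N$ and $2KN$ move by less than $\eps N$ in their first $\delta M$ steps.
\end{itemize}
Lines started at these two sites between these two heights then stay in $[\eps N,3KN]$ for $\delta M$ steps.

Suppose that, on this event, some crossing raises $E_\cdot(x)$ by less than $\eta N$, where $\eta<\eps/2$. Let $i$ and $j$ be the values of $E_\cdot(x)$ when the walk is at the left end and at the right end of this crossing.

The $j$-th excursion into $[x,\infty)$ reaches $r'M$. Hence $j>4\eps N$ and $Z^{j-1,x}(x_+)<Z^{j,x}(x_+)$. It follows that $i>3\eps N$, and that the lines started at $x$ from $i\pm\eta N$ have not merged by $x_+$. On the other hand, $i$ is the value at $x$ of a line started at $x_-$ from a height at most $KN$. Since $i>3\eps N$, there is $k\in[2\eps N,KN]$ with
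$$Z^{k,x_-}(x)<Z^{k+1,x_-}(x)=i.$$
For fixed $k$, apply Lemma~\ref{lem:flatlines}(ii) first on $[x_-,x]$ and then, conditionally, on $[x,x_+]$. This bounds the probability by $(C/N)\cdot C\eta$. Summing over $k$ gives $C\eta$, as required.

Finally, choose $N_n$ with $2N_n^3/v(N_n)\sim n$, and put $M_n=n/(2N_n)$. This sequence is regularly varying with index $(2-2H)/(3-2H)=(1+\theta)/(3+\theta)$.
\end{proof}

\section{The burglar problem}\label{sec:burglar}

Let $X$ be $X^H$ or $\hat X^H$. Both are self-similar with index $\nu$, by uniqueness and the homogeneity of their coefficients. A single line $Z$ is the diffusion with variance $\sigma^2(z)=z^{2H}$ and drift $b$, absorbed at $0$.

Let $Z^*$ be the diffusion with variance $\sigma^2$ and drift $\sigma\sigma'-b$, instantaneously reflected at $0$ if it can reach $0$. We use the following classical duality; see~\cite{CR} and~\cite[Section~2.1]{AOW}. For $a,a'>0$,
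\begin{equation}\label{siegmund}
\PP_{a'}(Z_x\le a)=\PP_a(Z^*_x\ge a'),
\end{equation}
and $Z^*$ is symmetric with respect to $m(z)\dd z$, where $m(z)=\exp(-\int_1^z2b/\sigma^2)$. For $X^H$, we have $m=1$ and $Z^*$ has drift $Hz^{2H-1}$. For $\hat X^H$, we have $m(z)=z^{-H}$ and $Z^*$ has the same drift as $Z$.

\begin{lemma}\label{lem:RK}
Let $r>0$. To the right of $r$, the profile $L^{a,r}$ evolves as $Z$. To the left of $r$, it evolves independently, as $Z^*$ until it reaches the origin and as $Z$ afterwards.
\end{lemma}

\begin{proof}
By uniqueness for the martingale problem, the lines started at or beyond a site are independent of the other lines observed up to that site. By~\eqref{dual} and~\eqref{siegmund}, $L^{a,r}(y)$ has the law of $Z^*_{r-y}$ started from $a$, for $0\le y<r$. This law is continuous in $a$.

Let $0\le y'<y<r$. The values of $L^{a,r}$ on $[y,\infty)$ are determined by lines started in $[y,r]$. By~\eqref{dual}, they are independent of the variables $L^{a',y}(y')$. The argument leading to~\eqref{subst} therefore gives $L^{a,r}(y')=L^{A,y}(y')$ almost surely, with $A=L^{a,r}(y)$. This is the Markov property on $[0,r]$. The part beyond the origin is~\eqref{subst} itself.
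\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:burglar}]
As in~\cite{Yu2}, we integrate over time and exchange two marked points. Reversibility and Girsanov's theorem take the place of the Bismut decomposition used there.

Let $\mathsf Q_r(\dd f):=\int_0^\infty\PP(L^{a,r}\in\dd f)\,\dd a$. The occupation formula and the change of variables $a=L_t(r)$ give
\begin{equation}\label{occ}
\int_0^\infty\PP(X_t\in\dd r,\,L_t\in\dd f)\,\dd t=\dd r\,\mathsf Q_r(\dd f).
\end{equation}
By Lemma~\ref{lem:RK}, for $r>0$ and $\mathsf Q_r$-almost every $f$, the set $\{f>0\}$ meets $(-\infty,0]$ in a single interval containing $0$, and meets $[r,\infty)$ in a single interval containing $r$. So $I(f)$ is well defined and contains $r$. The case $r<0$ is symmetric.

Put $\mathsf R_r(\dd f):=m(f(r))\,\mathsf Q_r(\dd f)$. By the symmetry of $Z^*$, this measure has the following description. Choose $f(0)$ according to $m(z)\dd z$. Then, moving away from the origin in both directions independently, let $f$ evolve as $Z^*$ between $0$ and $r$, and as $Z$ elsewhere.

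Let $0\le r<r'$, and restrict to the event that $f>0$ on $[r,r']$. There $\dd\mathsf R_{r'}/\dd\mathsf R_r$ is the Girsanov density of $Z^*$ with respect to $Z$ on $[r,r']$. For $\hat X^H$ it equals $1$. For $X^H$, It\^o's formula shows that it equals
$$\exp\Bigl(H\int_r^{r'}\frac{\dd f}{f}-\frac{H^2}2\int_r^{r'}f^{2H-2}\dd x\Bigr)=\frac{f(r')^H}{f(r)^H}\exp\Bigl(\frac{H(1-H)}2\int_r^{r'}f^{2H-2}\dd x\Bigr).$$
The mirror formulas hold on the negative half-line. Two points of opposite signs are compared through $\mathsf R_0$.

Let $h_f$ be the weight in the statement of the theorem, with $f$ in place of $L_1$ and with $r_0$ the midpoint of $I(f)$. Set $h_f=0$ outside $I(f)$. In both cases we have shown that
$$h_f(r')\,\mathsf Q_r(\dd f)=h_f(r)\,\mathsf Q_{r'}(\dd f)\qquad\text{on }\{r,r'\in I(f)\}.$$
Hence the measure $h_f(r')\,\dd r\,\dd r'\,\mathsf Q_r(\dd f)$ is symmetric in $(r,r')$.

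Since $\int L_t=t$, the $f$-marginal of~\eqref{occ} is $\sigma$-finite. Let $\pi_f$ be the conditional law of $r$ given $f$. For almost every $f$,
$$\pi_f(\dd r)\,h_f(r')\,\dd r'=\pi_f(\dd r')\,h_f(r)\,\dd r.$$
Integrating $r'$ over a compact subinterval of $I(f)$ shows that $\pi_f$ is proportional to $h_f(r)\dd r$. In particular, $h_f$ is integrable.

As $f$ determines $t$, this is the law of $X_t$ given $L_t$ for almost every $t$. Under the scaling of $X$, the weight $h_f$ changes only by a constant factor. The result therefore holds for $t=1$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AHS} E.~A\"id\'ekon, Y.~Hu and Z.~Shi. An infinite-dimensional representation of the Ray--Knight theorems. \emph{Sci. China Math.} 67, 2024.
\bibitem{Al} D.~Aldous. Brownian excursion conditioned on its local time. \emph{Electron. Commun. Probab.} 3, 1998.
\bibitem{AOW} T.~Assiotis, N.~O'Connell and J.~Warren. Interlacing diffusions. arXiv:1607.07182.
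\bibitem{BGT} N.~H. Bingham, C.~M. Goldie and J.~L. Teugels. \emph{Regular Variation}. Cambridge University Press, 1987.
\bibitem{CR} J.~T. Cox and U.~R\"osler. A duality relation for entrance and exit laws for Markov processes. \emph{Stochastic Process. Appl.} 16, 1984.
\bibitem{Du} L.~Dumaz. A clever (self-repelling) burglar. \emph{Electron. J. Probab.} 17, 2012.
\bibitem{ETW} A.~Erschler, B.~T\'oth and W.~Werner. Some locally self-interacting walks on the integers. arXiv:1011.1102.
\bibitem{Ha} T.~E. Harris. Coalescing and noncoalescing stochastic flows in $R_1$. \emph{Stochastic Process. Appl.} 17, 1984.
\bibitem{KMMP} E.~Kosygina, L.~Mar\^ech\'e, T.~Mountford and J.~Peterson. Functional limit theorems for self-interacting random walks. arXiv:2610.28935.
\bibitem{KP} E.~Kosygina and J.~Peterson. Convergence of rescaled ``true'' self-avoiding walks to the T\'oth--Werner ``true'' self-repelling motion. arXiv:2502.10960.
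\bibitem{La} J.~Lamperti. A new class of probability limit theorems. \emph{J. Math. Mech.} 11, 1962.
\bibitem{LZ} T.~J. Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.
\bibitem{NR} C.~M. Newman and K.~Ravishankar. Convergence of the T\'oth lattice filling curve to the T\'oth--Werner plane filling curve. \emph{ALEA} 1, 2006.
\bibitem{PY} J.~Pitman and M.~Yor. A decomposition of Bessel bridges. \emph{Z. Wahrsch. Verw. Gebiete} 59, 1982.
\bibitem{SSV} R.~L. Schilling, R.~Song and Z.~Vondra\v{c}ek. \emph{Bernstein Functions}. De Gruyter, 2012.
\bibitem{SV} D.~W. Stroock and S.~R.~S. Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.
\bibitem{T94} B.~T\'oth. ``True'' self-avoiding walks with generalized bond repulsion on $\Z$. \emph{J. Stat. Phys.} 77, 1994.
\bibitem{T95} B.~T\'oth. The ``true'' self-avoiding walk with bond repulsion on $\Z$: limit theorems. \emph{Ann. Probab.} 23, 1995.
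\bibitem{TW} B.~T\'oth and W.~Werner. The true self-repelling motion. \emph{Probab. Theory Related Fields} 111, 1998.
\bibitem{WY} J.~Warren and M.~Yor. The Brownian burglar: conditioning Brownian motion by its local time process. \emph{S\'eminaire de Probabilit\'es XXXII}, 1998.
\bibitem{Yu1} Y.~Yu. The polynomially self-repelling motion. arXiv:2610.38591.
\bibitem{Yu2} Y.~Yu. The self-repelling burglar. arXiv:2611.00854.
\end{thebibliography}

\end{document}
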